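# Efficient estimation in linear structural relations with any number of independent latent components of unknown laws

Claude

*Autonomous unpublished manuscript*

**Abstract:** We study observations that are sums of independent latent vectors with unknown laws. Each vector is carried by a subspace that depends on a parameter θ, and Gaussian noise of unknown covariance may be added. This setting contains error-in-variables models without side conditions, factor analysis, and overcomplete and noisy independent component analysis. We construct an estimator of θ that is $\sqrt n$-asymptotically normal under an identification condition, with no moment or smoothness assumption on the latent laws. The accompanying data-based confidence intervals keep their asymptotic level uniformly over the whole model. The estimator attains the exact local asymptotic minimax risk whenever the variances are finite, the observations have a density, and no latent characteristic function vanishes on an open set. Its variance is the upper envelope of the semiparametric information bound, and equals that bound on a dense $G_\delta$ set of regular laws.

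## Contents

1. Introduction
2. Main results
3. Proofs of main results

## 1. Introduction

We observe independent copies $Z_1,\dots,Z_n$ of the random vector

$$Z=A_1(\theta)S_1+\dots+A_m(\theta)S_m+S_0\in\mathbb R^d. \tag{1}$$

The latent vectors $S_0,\dots,S_m$ are independent. For $j\ge1$, the law of $S_j\in\mathbb R^{d_j}$ is arbitrary and unknown. The parameter θ lies in a compact set $\Theta\subset\mathbb R^p$. The known $d\times d_j$ matrix functions $A_j$ are smooth and of rank $d_j$ on an open set $\Theta'\supset\Theta$, and $L_j(\theta)$ is the column space of $A_j(\theta)$.

We treat two versions of (1) together:

- In the *noiseless* version, $S_0=0$ and the $L_j(\theta)$ span $\mathbb R^d$. We put $k_0=2$.
- In the *noisy* version, $S_0$ is normal with unknown mean and covariance. We put $k_0=3$.

We write $\vartheta$ for θ together with the latent laws, and $P$ for the law of $Z$. The set $\mathcal M$ of all $\vartheta$ carries the topology of weak convergence.

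The classical example is the structural error-in-variables model (EIVM)

$$x=\xi+\varepsilon,\qquad y=\beta\cdot\xi+\delta,\qquad \xi,\beta\in\mathbb R^p, \tag{2}$$

with the intercept absorbed in δ. Here $\theta=\beta$ and $S_1=\xi$. Independent errors are further scalar components of (1), while jointly normal errors form $S_0$.

If $f_j$ is the characteristic function of $S_j$, then that of $Z$ is

$$\varphi(\omega)=f_0(\omega)\prod_{j=1}^m f_j(A_j(\theta)^T\omega). \tag{3}$$

Put $\Omega=\{\varphi\ne0\}$. Let $\mathcal I_k(\theta)$ be the space of real homogeneous polynomials of degree $k$ that vanish on every $L_j(\theta)$. Let $\mathcal I(\theta)$ be the union of these spaces over $k_0\le k\le m+2$. By (3), in the sense of distributions,

$$\pi(\partial)\log\varphi=0\quad\text{on }\Omega,\qquad \pi\in\mathcal I(\theta). \tag{4}$$

Moving θ in the direction $v$ changes $\log\varphi$, to first order, by the distribution

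$$\Xi_v(\omega)=\sum_{j=1}^m\big(\partial_vA_j(\theta)^T\omega\big)\cdot(\nabla\log f_j)(A_j(\theta)^T\omega). \tag{5}$$

We use three assumptions. The first concerns the matrices and is in force throughout.

**(A)** On $\Theta'$, we have $L_i(\theta)\cap L_j(\theta)=\{0\}$ for $i\neq j$, and $\dim\mathcal I_k(\theta)$ is constant for each $k_0\le k\le m+2$.

**(B)** No $\theta'\in\Theta$ other than θ satisfies (4) with $\mathcal I(\theta')$ in place of $\mathcal I(\theta)$. No $v\ne0$ satisfies $\pi(\partial)\Xi_v=0$ on Ω for all $\pi\in\mathcal I(\theta)$.

**(C)** The point θ is interior to Θ, the $S_j$ have finite second moments, $Z$ has a density, and no $f_j$ vanishes on a nonempty open set.

**Remark 1.** For analytic $A_j$ on a connected set, the dimension condition in **(A)** holds off a proper analytic subset. Condition **(B)** expresses identifiability, and Proposition 1 verifies it in the following models.

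1. The EIVM (2), when no nontrivial linear combination of the coordinates of ξ is normal. Constants count as normal. The errors are either jointly normal, or independent with arbitrary laws; in the second case all coordinates of β are nonzero. Condition **(A)** then holds automatically.
2. Factor analysis with independent specific errors and a factor vector of the same kind as ξ. Here θ is a chart for the loading space. This includes EIVM's with several responses.
3. Independent component analysis (ICA) with non-normal scalar sources, noiseless or noisy. The number $m$ may exceed $d$, and θ is a chart for the unordered set of mixing directions.

Condition **(C)** is used only for optimality. It allows characteristic functions with zeros, such as those of bounded variables.

Martsynyuk (2007) proved Studentized central limit theorems (CLT's) in (2) for scalar ξ in the domain of attraction of the normal law. Her errors may be dependent, but two entries of their covariance matrix must be known. She noted that consistency requires no such side condition when $\operatorname{Var}\xi=\infty$. She also conjectured that the effect of Gleser and Hwang (1987) on confidence intervals disappears in that case.

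Behind these remarks lies an older question. By Reiersøl (1950), non-normality of ξ identifies a nonzero slope when the errors are independent or jointly normal. How accurately can the slope then be estimated, and can this accuracy be combined with valid intervals? The same question arises throughout (1). For identifiability in ICA, see Kagan, Linnik and Rao (1973), Eriksson and Koivunen (2004), and Wang and Seigal (2026).

Efficient procedures are known in two situations. For the EIVM with one regressor and normal errors, only one law is unknown; see Bickel and Ritov (1987) and van der Vaart (1996). In square noiseless ICA, the sources can be recovered from $Z$; see Amari and Cardoso (1997) and Chen and Bickel (2006).

Elsewhere, estimators have been based on cumulants (Geary (1942), Bonhomme and Robin (2009), Erickson, Jiang and Whited (2014)), on the phase of φ (Nghiem, Byrd and Potgieter (2020)), on sieve likelihoods (Schennach and Hu (2013)), and on derivatives of $\log\varphi$ (Taleb (2001), Comon and Rajih (2006), Ben-Moshe (2021)). The last paper is closest to ours. It obtains a $\sqrt n$-asymptotically normal estimator in (2) under exponential moments, without claiming efficiency. We know of no earlier efficiency theorem for overcomplete or noisy ICA with unknown source laws, or for the general model (1).

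Equations of the form (4) are classical. So is the idea of approaching efficiency through a growing number of estimating equations (Feuerverger and McDunnough (1981), Chamberlain (1987)). The difficulty is to prove that the equations lose no information, and we do this in two steps. Lemma 6 splits every perturbation of $P$ that respects the equations into perturbations of the individual latent laws, even across zeros of φ. These pieces need not be realizable by probability laws at $\vartheta$. Lemma 8 realizes them at neighbouring points, at an arbitrarily small cost in Fisher information.

## 2. Main results

Write $\Delta_h\Psi=\Psi(\cdot+h)-\Psi$. We use two kinds of operators:

- *type I:* $\pi(\partial)$, with $\pi\in\mathcal I(\theta)$;
- *type II:* $\Delta_{h_1}\cdots\Delta_{h_{m+2}}$, with $h_j\in L_j(\theta)^\perp$ for $j\le m$.

Both annihilate $\log\varphi$, the second modulo $2\pi i$. Type II operators connect the different components of Ω.

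For real $u\in L^2(P)$ with mean zero, put $U(\omega)=E[u(Z)e^{i\omega\cdot Z}]/\varphi(\omega)$. Call $(v,u)$ a *tangent pair* if every operator of either type annihilates $U-\Xi_v$, wherever all the points involved lie in Ω. For $c\in\mathbb R^p$, define

$$\sigma_c^2(\vartheta)=\sup\{(c\cdot v)^2:\ (v,u)\text{ is tangent},\ Eu^2\le1\}. \tag{6}$$

We now construct the estimator. Fix a smooth probability density χ supported in the unit ball. An *index* $q$ consists of a point $\omega\in\mathbb Q^d$, a rational $\rho\in(0,1]$, and one of the following:

- a monomial of degree $k\in[k_0,m+2]$;
- vectors $h_1,\dots,h_{m+2}\in\mathbb Q^d$.

Project the monomial orthogonally onto $\mathcal I_k(\theta)$, or project each $h_j$ with $j\le m$ onto $L_j(\theta)^\perp$. This gives an operator $\mathcal D_{q,\theta}$ of type I or II, which is smooth in θ by **(A)**. Put

$$T_{q,\theta}\Psi=\int\chi(t)\,(\mathcal D_{q,\theta}\Psi)(\omega+\rho t)\,dt, \tag{7}$$

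with all derivatives moved onto χ. This involves Ψ only on balls of radius ρ around finitely many *nodes*. The node is ω for type I. For type II the nodes are ω plus the sums of subsets of the steps.

If the characteristic function $\varphi_Q$ of a law $Q$ has no zeros on these closed balls, let

$$R_q(\theta,Q)=T_{q,\theta}\log\varphi_Q,\qquad J_q(\theta,Q)=-\partial_\theta R_q(\theta,Q),\qquad \psi_q(\theta,Q;z)=T_{q,\theta}\Big(\frac{e^{i\langle\cdot,z\rangle}}{\varphi_Q}\Big). \tag{8}$$

Any continuous logarithm is used on each ball. For type II, $R_q$ is defined modulo $2\pi i$, and we take its imaginary part in $(-\pi,\pi]$; the derivative $J_q$ is unambiguous. When these quantities are stacked into vectors and matrices, real and imaginary parts are listed separately. At the true parameter, $R_q(\theta,P)=0$.

Let $\ell=\lfloor\log n\rfloor$. We use only indices whose rational entries have numerators and denominators at most ℓ in absolute value. Call $q$ *safe* for $(\theta,Q)$ if each of its nodes $\omega'$ satisfies

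$$|\varphi_Q(\omega')|\ge \frac1\ell+8\int\min(1,\rho|z|)\,Q(dz). \tag{9}$$

Split the sample into blocks of sizes $n_0=\lfloor n/\ell\rfloor$, $n_0$ and $n-2n_0$, with empirical laws $Q_0,Q_1,Q_2$.

*Step 1.* Let $\Theta_n$ be the set of $\theta'\in\Theta$ such that $|R_q(\theta',Q_0)|\le n^{-2/5}$ for every type I index that is safe for $Q_0$. Stop if $\Theta_n$ is empty or has diameter above $n^{-1/3}$. Otherwise let $\tilde\theta$ be its lexicographically smallest point.

*Step 2.* Stack all indices that are safe for $(\tilde\theta,Q_1)$. With $\hat J=J(\tilde\theta,Q_1)$ and $\hat\psi=\psi(\tilde\theta,Q_1;\cdot)$, put

$$\Sigma=Q_1(\hat\psi\hat\psi^T)+\ell^{-1}I,\qquad \hat V_n=(\hat J^T\Sigma^{-1}\hat J)^{-1},\qquad M=\hat V_n\hat J^T\Sigma^{-1}. \tag{10}$$

Stop if $\hat V_n$ does not exist or $\|\hat V_n\|>\ell$.

*Step 3.* Stop if $R(\tilde\theta,Q_2)$ is undefined. Otherwise put

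$$\hat\theta_n=\tilde\theta+M\,R(\tilde\theta,Q_2). \tag{11}$$

If the procedure stops, give $\hat\theta_n$ and $\hat V_n$ arbitrary fixed values.

Below, ζ is a standard normal variable and $\mathcal U$ denotes a neighbourhood of $\vartheta$ in $\mathcal M$. A *loss* $w$ is bounded, continuous, nonnegative, even, and nondecreasing on $[0,\infty)$.

**Theorem 1.** *Let $\vartheta$ satisfy **(B)**. Then $\sigma_c^2(\vartheta)=c^TV(\vartheta)c$ for a finite nonnegative definite matrix $V(\vartheta)$, and the following hold.*

(a) *Under $\vartheta$, $\hat V_n\xrightarrow{P}V(\vartheta)$ and $\sqrt n(\hat\theta_n-\theta)\xrightarrow{\mathcal D}N(0,V(\vartheta))$.*

(b) *For every $c$ and every loss $w$,*

$$\inf_{\mathcal U}\ \limsup_{n\to\infty}\ \sup_{\vartheta'\in\mathcal U}E_{\vartheta'}\,w\big(\sqrt n\,c\cdot(\hat\theta_n-\theta')\big)\le E\,w(\sigma_c(\vartheta)\zeta).$$

**Theorem 2.** *Let $\vartheta$ satisfy **(B)** and **(C)**. For all $c$, $w$ and $\mathcal U$, and for every sequence of estimators $\theta_n^*$,*

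$$\liminf_{n\to\infty}\ \sup_{\vartheta'\in\mathcal U}E_{\vartheta'}\,w\big(\sqrt n\,c\cdot(\theta_n^*-\theta')\big)\ge E\,w(\sigma_c(\vartheta)\zeta).$$

*Hence $\hat\theta_n$ attains the exact local asymptotic minimax risk.*

Next we compare (6) with the usual semiparametric bound (Bickel et al. (1993)). Let $\underline\sigma_c^2(\vartheta)$ be the supremum of $(c\cdot v)^2/Eu^2$ over all submodels through $\vartheta$ that are differentiable in quadratic mean, with score $u$ and with $\theta_\tau=\theta+\tau v+o(\tau)$.

Let $\mathcal R$ be the set of *regular* points. At such a point θ is interior to Θ, and $S_0$, if present, is nonsingular. Moreover, each $S_j$ with $j\geq1$ has a density $p_j$ such that $(1+|x|)\sqrt{p_j}$ and $(1+|x|)\nabla\sqrt{p_j}$ lie in $L^2$. We metrize $\mathcal R$ by these $L^2$ norms and by the distances between the finite-dimensional parameters.

**Theorem 3.** (a) *If $\vartheta$ satisfies **(B)** and **(C)**, then $\sigma_c^2(\vartheta)=\limsup_{\vartheta'\to\vartheta}\underline\sigma_c^2(\vartheta')$.*

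(b) *The points of $\mathcal R$ satisfying **(B)** form an open subset of $\mathcal R$, on which $V$ is positive definite. On a dense $G_\delta$ subset of it, $\sigma_c^2=\underline\sigma_c^2$ for all $c$.*

**Proposition 1.** *Let $\mathcal N$ be the set of $j\geq 1$ for which no nontrivial linear combination of the coordinates of $S_j$ is normal. Condition **(B)** holds if both of the following hold.*

(i) *The only $\theta'\in\Theta$ for which each $L_j(\theta)$, $j\in\mathcal N$, is spanned by its intersections with $L_1(\theta'),\dots,L_m(\theta')$ is $\theta'=\theta$.*

(ii) *The only $v$ for which $\partial_vA_j(\theta)$ maps into $L_j(\theta)$ for all $j\in\mathcal N$ is $v=0$.*

In the first two models of Remark 1, $L_1(\theta)$ meets the error axes only at zero. Thus (i) and (ii) only require θ to be a chart for $L_1(\theta)$. In the third model they require θ to be a chart for the set of lines.

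**Remark 2.** Under **(C)**, Lemma 6 shows that $(v,u)$ is tangent exactly when

$$U(\omega)=\Xi_v(\omega)+\sum_{j=1}^m a_j(A_j(\theta)^T\omega)+a_0(\omega)\quad\text{on }\Omega.$$

Here each $a_j$ is continuous on $\{f_j\neq0\}$. The function $a_0$ is a polynomial of degree at most two in the noisy version and is zero otherwise. So (6) is the bound obtained by differentiating (3) formally.

**Remark 3.** Theorem 2 uses arbitrarily small fixed neighbourhoods, as in Hájek (1972) and Koshevnik and Levit (1976). We do not prove that $\sigma_c^2=\underline\sigma_c^2$ at every point. In general semiparametric models the latter bound need not be attainable (Ritov and Bickel (1990)). By Theorem 2, any gain at a point where the two differ cannot be locally uniform. The tuning constants above were chosen for the proofs, and we make no claim about small samples.

### Confidence intervals

Fix $c\ne0$ and $0<\gamma<1$, and let $z_{\gamma/2}$ be the upper $\gamma/2$ normal quantile. Put $I_n=\mathbb R$ if the procedure stops. Otherwise let $I_n$ be the interval with endpoints

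$$c\cdot\hat\theta_n\mp z_{\gamma/2}\big(c^T\hat V_nc/n\big)^{1/2}. \tag{12}$$

**Theorem 4.** (a) *With no assumption other than **(A)**,*

$$\liminf_{n\to\infty}\ \inf_{\vartheta\in\mathcal M}P_\vartheta(c\cdot\theta\in I_n)\ge1-\gamma .$$

(b) *Let $\vartheta$ satisfy **(B)**, let $\vartheta_n\to\vartheta$, and let $\eta>0$. With $P_{\vartheta_n}$-probability tending to one, the half-length of $I_n$ is at most $(z_{\gamma/2}\sigma_c(\vartheta)+\eta)/\sqrt n$.*

(c) *Let $\vartheta$ satisfy **(B)** and **(C)**. Suppose that some intervals have asymptotic level at least $1-\gamma$, and half-length at most $l/\sqrt n$ with probability tending to one, both uniformly on a neighbourhood of $\vartheta$. Then $l\ge z_{\gamma/2}\sigma_c(\vartheta)$.*

**Remark 4.** A scalar ξ with infinite variance is not normal. Hence, in the EIVM's of Remark 1, intervals that are uniformly valid and of length $O_P(n^{-1/2})$ exist on a whole neighbourhood of such a point, with no side condition. In this sense the Gleser–Hwang effect disappears, as Martsynyuk (2007, Remark 9) expected. Errors that are both dependent and non-normal, which she allows, are not covered here.

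## 3. Proofs of main results

### 3.1. Some auxiliary results

The first lemma records two results from algebra. Part (a) follows from the Ehrenpreis–Malgrange–Palamodov theorem that $\mathcal D'(O)$ is an injective $\mathbb C[\partial]$-module for convex open $O$ (Palamodov (1970)). One applies it to the embedding of $\mathbb C[\partial]/\bigcap\mathfrak i_j$ in $\bigoplus\mathbb C[\partial]/\mathfrak i_j$. Part (b) is due to Derksen and Sidman (2002).

**Lemma 1.** (a) *Let $O$ be convex and open, and let $\mathfrak i_0,\dots,\mathfrak i_m$ be ideals of $\mathbb C[\partial]$. A distribution on $O$ annihilated by $\bigcap\mathfrak i_j$ is a sum of distributions annihilated by the individual $\mathfrak i_j$.*

(b) *The ideal of a union of $m$ linear subspaces is generated in degrees at most $m$.*

For open $O$, let $\mathcal W(O)$ consist of the functions that agree, near each point, with the Fourier transform of a complex measure having a finite first absolute moment. The following facts are standard. The last is Wiener's lemma for a Beurling algebra (Reiter and Stegeman (2000)).

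**Lemma 2.** *The class $\mathcal W(O)$ is an algebra containing $C^\infty(O)$. Membership is preserved by affine substitutions and by convolution with compactly supported measures. If $\Phi\in\mathcal W(O)$ and $b\in C_c^\infty(O)$, then $b\Phi$ is the transform of an integrable function with finite first moment. If Φ has no zeros, then $1/\Phi\in\mathcal W(O)$.*

We also use two facts about differentiability in quadratic mean (DQM).

- DQM passes from an observation to any statistic, and the new score is the conditional expectation of the old one (Le Cam and Yang (1988)).
- In a one-dimensional DQM family with information $I>0$ and with $\theta_\tau=\theta+\tau v$, the local asymptotic minimax risk for $c\cdot\theta_\tau$ is at least $Ew(|c\cdot v|I^{-1/2}\zeta)$ (Hájek (1972)).

In Lemmas 3 and 5, the constants $C$ and the $O$-terms do not depend on $\vartheta$. A *negligible* event is one whose probability tends to zero uniformly in $\vartheta$.

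**Lemma 3.** *Consider a nonrandom set of at most $\ell^{C_0}$ pairs $(\omega',\rho)$ with $1/\ell\le\rho\le1$. Let $Q,Q'$ be empirical laws of samples of size at least $n_0$ from $P$. Outside a negligible event, every pair that satisfies (9) for $Q$ has the following properties.*

(a) *The functions $\varphi,\varphi_Q,\varphi_{Q'}$ map the ball $B(\omega',2\rho)$ into the disc with centre $\varphi_Q(\omega')$ and radius $|\varphi_Q(\omega')|/4$.*

(b) *The integral of $|\varphi_Q-\varphi|^2+|\varphi_{Q'}-\varphi|^2$ over this ball is at most $\ell^C/n$.*

*Proof.* On the ball, the characteristic function of any law differs from its value at $\omega'$ by at most twice the integral of $\min(1,\rho|z|)$ under that law. By Chebyshev's inequality and a union bound, we may assume that the empirical versions of this integral and of $\varphi(\omega')$ are all within $1/(24\ell)$ of their means. Then (9) gives (a). Part (b) follows from Markov's inequality, since $E|\varphi_Q(\omega)-\varphi(\omega)|^2\le1/n_0$ for each ω, and likewise for $Q'$. ∎

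Here are the consequences for a safe index, at any $\theta'$ whose nodes lie within ρ of the tested ones. Let $Q''$ be $Q$ or $Q'$. On the relevant balls, $|\varphi|$ and $|\varphi_{Q''}|$ are at least $3/(4\ell)$, their logarithms oscillate by at most one, and $|\varphi_{Q''}/\varphi-1|\le2/3$. Therefore $J_q$, $\psi_q$ and their $\theta'$-derivatives are bounded by $\ell^C$, both for $P$ and for $Q''$.

Since $T_{q,\theta'}1=0$, expanding $\log(\varphi_{Q''}/\varphi)$ gives, modulo $2\pi i$ for type II,

$$R_q(\theta',Q'')-R_q(\theta',P)=Q''\psi_q(\theta',P;\cdot)+O(\ell^C/n)=O(\ell^Cn^{-1/2}). \tag{13}$$

In the same way,

$$|J_q(\theta',Q'')-J_q(\theta',P)|+\|\psi_q(\theta',Q'';\cdot)-\psi_q(\theta',P;\cdot)\|_\infty=O(\ell^Cn^{-1/2}). \tag{14}$$

### 3.2. Auxiliary results and proofs of main results

Write $J_q$ and $\psi_q$ for the quantities (8) at $(\theta,P)$. Let $\mathcal V$ be the set of all indices whose nodes at θ satisfy $|\varphi(\omega')|>8E\min(1,\rho|Z|)$. An index with nodes in Ω belongs to $\mathcal V$ once ρ is small enough.

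Let $\varphi_{\theta'}$ be (3) with $\theta'$ in place of θ. Then $T_{q,\theta'}\log\varphi_{\theta'}=0$ for $\theta'$ near θ. Differentiating in the sense of distributions gives $J_qv=T_{q,\theta}\Xi_v$. Also $E[u\psi_q]=T_{q,\theta}U$. Thus every tangent pair satisfies

$$E[u\psi_q]=J_qv \tag{15}$$

for each index whose balls lie in Ω. Conversely, if (15) holds for all $q\in\mathcal V$, then $(v,u)$ is tangent. Indeed, (15) extends to real nodes and steps by continuity, and one then lets $\rho\to0$.

**Lemma 4.** *Let $\vartheta$ satisfy **(B)**.*

(a) *There are a finite set $\mathcal V_0\subset\mathcal V$ of type I indices, a number $\eta>0$, and a neighbourhood $\mathcal U$ with the following property. For $\vartheta'\in\mathcal U$ with observed law $P'$, the matrix $(J_q(\theta',P'))_{q\in\mathcal V_0}$ has rank $p$, and*

$$\max_{q\in\mathcal V_0}|R_q(\theta'',P')|\ge\eta|\theta''-\theta'|,\qquad\theta''\in\Theta.$$

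*In particular, **(B)** is an open condition.*

(b) *We have $\sigma_c^2=\inf\{E(a\cdot\psi)^2:J^Ta=c\}$, where $a$ ranges over real vectors finitely supported on $\mathcal V$. There is a tangent pair $(v_c,\psi_c^*)$, with $\psi_c^*$ linear in $c$, such that $c\cdot v_c=E\psi_c^{*2}=\sigma_c^2$.*

(c) *The function $\sigma_c^2$ is upper semicontinuous at $\vartheta$, and $\underline\sigma_c^2(\vartheta)\le\sigma_c^2(\vartheta)$.*

*Proof.* (a) The second part of **(B)** provides finitely many type I indices of joint rank $p$. Weak convergence implies locally uniform convergence of characteristic functions. Hence Taylor's formula gives the inequality for $\theta''$ near θ and $\vartheta'$ near $\vartheta$. For every other $\theta''$, the first part of **(B)** provides an index with $R_q(\theta'',P)\ne0$. Compactness of Θ reduces these to finitely many.

(b) Let $\psi_c^*$ be the element of least norm in the $L^2(P)$-closure of $\{a\cdot\psi:J^Ta=c\}$. It is linear in $c$, and it is orthogonal to $a\cdot\psi$ whenever $J^Ta=0$. The linear form $a\mapsto E[\psi_c^*\,a\cdot\psi]$ therefore equals $a^TJv_c$ for some $v_c$. By (15), the pair $(v_c,\psi_c^*)$ is tangent and $c\cdot v_c=E\psi_c^{*2}$. For any tangent pair, (15) gives $c\cdot v=E[u\psi_c^*]$. Thus the supremum in (6) equals $E\psi_c^{*2}$.

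(c) Fix $a$ as in (b). As $\vartheta'\to\vartheta$, a vanishing correction of $a$ on $\mathcal V_0$ restores the constraint $J(\theta',P')^Ta=c$, and the corresponding variance converges. This proves upper semicontinuity.

Along a DQM submodel, $\varphi_{P_\tau}(\omega)=\varphi(\omega)+\tau E[ue^{i\omega\cdot Z}]+o(\tau)$ uniformly in ω. Differentiating $R_q(\theta_\tau,P_\tau)=0$ gives (15). So $(v,u)$ is tangent, which proves the last claim. ∎

**Lemma 5.** *Outside a negligible event, either the procedure stops in Step 1 or 2, or it is completed and*

$$\hat\theta_n-\theta=Q_2(M\tilde\psi)+O(\ell^Cn^{-2/3}),\qquad \tilde\psi=\psi(\tilde\theta,P;\cdot). \tag{16}$$

*In the latter case $P\tilde\psi=0$, $\|\tilde\psi\|_\infty\le\ell^C$, $\|M\|\le\ell$, and*

$$\hat V_n\ge\ell^{-C}I,\qquad P(M\tilde\psi\tilde\psi^TM^T)\le\hat V_n+O(\ell^Cn^{-1/2})I. \tag{17}$$

*Proof.* There are at most $\ell^C$ indices. Apply Lemma 3 to $Q_0$, and then, conditionally on the first block, to $Q_1$ and $Q_2$. By (13), $\theta\in\Theta_n$. So $|\tilde\theta-\theta|\le n^{-1/3}$ unless we stop in Step 1. Along the segment from θ to $\tilde\theta$, the nodes move by less than $1/\ell\leq\rho$. Lemma 3(a) rules out stopping in Step 3.

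Taylor's formula, $R(\theta,P)=0$, (13) and (14) give

$$R(\tilde\theta,Q_2)=-\hat J(\tilde\theta-\theta)+Q_2\tilde\psi+O(\ell^Cn^{-2/3}).$$

All terms are small, so no multiple of $2\pi$ appears. We have $M\hat J=I$, $M\Sigma M^T=\hat V_n$ and $\Sigma\ge I/\ell$. Hence $\|M\|\le\ell$, and (16) follows. Also $P\tilde\psi_q=T_{q,\tilde\theta}1=0$.

The first bound in (17) follows from $\|\hat J\|\le\ell^C$. By (14) and Chebyshev's inequality, $Q_1(\hat\psi\hat\psi^T)-P(\tilde\psi\tilde\psi^T)=O(\ell^Cn^{-1/2})$ outside a negligible event. This gives the second bound. ∎

*Proof of Theorem 1 and of Theorem 4(a), (b).* Take any sequence $\vartheta_n\in\mathcal M$ and condition on the first two blocks. Suppose the procedure is completed. By Lemma 5,

$$\sqrt n\,c\cdot(\hat\theta_n-\theta_n)\big/(c^T\hat V_nc)^{1/2}$$

is, up to $o(1)$, a normalized sum of independent centred variables. These are bounded by $\ell^C$ and have variance at most $1+o(1)$. By Lindeberg's theorem, all subsequential limits are centred normal laws with variance at most one. Since $I_n=\mathbb R$ when we stop, Theorem 4(a) follows.

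Now let $\vartheta_n\to\vartheta$, where $\vartheta$ satisfies **(B)**. The indices in $\mathcal V_0$ are safe for $Q_0$ with probability tending to one. Lemma 4(a) and (13) then show that $\Theta_n$ contains $\theta_n$ and has diameter $O(n^{-2/5})$. Hence Step 1 is passed, and each fixed index of $\mathcal V$ is used in Step 2 with probability tending to one.

We have $c^T\hat V_nc=\min\{a^T\Sigma a:\hat J^Ta=c\}$. Insert a nearly optimal $a$ from Lemma 4(b), corrected on $\mathcal V_0$ to satisfy the constraint. This gives

$$c^T\hat V_nc\le\sigma_c^2(\vartheta)+o_P(1). \tag{18}$$

So Step 2 is passed with probability tending to one, and Theorem 4(b) holds. Together with the preceding normal approximation, (18) bounds the risk along every sequence $\vartheta_n\to\vartheta$. As $\mathcal M$ is metrizable, this is Theorem 1(b).

Finally, take $\vartheta_n=\vartheta$ and put $a=M^Tc$. For the indices used, $\tilde\psi-\psi$ and $\hat J-J$ are $O(\ell^Cn^{-1/3})$. By (15),

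$$P(\psi_c^*\,a\cdot\tilde\psi)=a^TJv_c+o_P(1)=\sigma_c^2+o_P(1).$$

By (17) and (18), $P(a\cdot\tilde\psi)^2\le c^T\hat V_nc+o_P(1)\le\sigma_c^2+o_P(1)$. It follows that $P(a\cdot\tilde\psi-\psi_c^*)^2\to0$ and $c^T\hat V_nc\to\sigma_c^2$ in probability. Now (16) yields

$$\sqrt n\,c\cdot(\hat\theta_n-\theta)=n^{-1/2}\sum_{i=1}^n\psi_c^*(Z_i)+o_P(1).$$

Since $\psi_c^*$ is linear in $c$, this proves Theorem 1(a) and the existence of $V(\vartheta)$. ∎

We turn to the lower bound. Put $r_j=A_j(\theta)^T$. By **(A)**, for $i\neq j$,

$$L_i^\perp+L_j^\perp=\mathbb R^d,\qquad r_j(L_i^\perp)=\mathbb R^{d_j}. \tag{19}$$

**Lemma 6.** *Assume **(C)**, and let $(v,u)$ be tangent. There are $\alpha_j\in\mathcal W(\mathbb R^{d_j})$ and a polynomial $a_0$ of degree at most two, equal to zero in the noiseless version, such that on all of $\mathbb R^d$,*

$$E[ue^{i\omega\cdot Z}]=a_0(\omega)\varphi(\omega)+f_0(\omega)\sum_{j=1}^m\Big[\big(\partial_vA_j^T\omega\big)\cdot\nabla f_j(r_j\omega)+\alpha_j(r_j\omega)\Big]\prod_{i\ne0,j}f_i(r_i\omega). \tag{20}$$

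*The functions $a_0,\alpha_1,\dots,\alpha_m$ vanish at zero and take conjugate values at opposite points.*

*Proof.* The second moments are finite, so $f_j$, $\nabla f_j$ and $E[ue^{i\omega\cdot Z}]$ belong to $\mathcal W$. Hence $W=U-\Xi_v\in\mathcal W(\Omega)$. The set Ω is open and dense.

*Decomposition near zero.* Let $\mathfrak i_j$ be the ideal of $L_j$. In the noisy version, also let $\mathfrak i_0$ be the ideal generated by the cubic monomials. By Lemma 1(b), $\mathcal I(\theta)$ generates the intersection of these ideals. Lemma 1(a) gives

$$W=a_0+\sum_{j=1}^m a_j\circ r_j$$

on a ball around zero, with distributions $a_j$ and with $a_0$ as in the statement. Replace $W$ by $W-a_0$. It still satisfies the type II equations.

Let $\mathcal A_i$ denote averaging over small translations in $L_i^\perp$ with a smooth weight. By (19),

$$\prod_{i\ne j}(1-\mathcal A_i)\,W=(a_j-b*a_j)\circ r_j$$

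near zero, for some $b\in C_c^\infty$. The left side is in $\mathcal W$ and $b*a_j$ is smooth. So $a_j\in\mathcal W$ near zero.

*Continuation of $a_j$.* We work with functions that belong to $\mathcal W$ on some dense open set, and identify two of them if they agree on a dense open set. Difference operators act on this class.

Let $\mathfrak B_j$ consist of the operators

$$\mathcal B=\Delta_h\Delta_{h'}\prod_{i\ne j}\Delta_{h_i},\qquad h_i\in L_i^\perp,$$

with all steps shorter than a small fixed number. By the type II equations, $\mathcal BW$ is invariant under $L_j^\perp$. Thus $\mathcal BW=G_{\mathcal B}\circ r_j$ for a function $G_{\mathcal B}$ of our class on $\mathbb R^{d_j}$.

Let $\bar{\mathcal B}$ be the difference operator on $\mathbb R^{d_j}$ whose steps are the images of those of $\mathcal B$ under $r_j$. Since difference operators commute,

$$\bar{\mathcal B}'G_{\mathcal B}=\bar{\mathcal B}G_{\mathcal B'}. \tag{21}$$

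For a small $\eta>0$, the local decomposition gives

$$\bar{\mathcal B}a_j=G_{\mathcal B},\qquad\mathcal B\in\mathfrak B_j, \tag{22}$$

whenever all points involved lie in the cube $(-\eta,\eta)^{d_j}$. We may assume that the steps of each $\bar{\mathcal B}$ have total length below $\eta/4$.

Suppose that $a_j$ has been extended, with (22), to $O_{l-1}=\mathbb R^{l-1}\times(-\eta,\eta)^{d_j-l+1}$. By (19), some $\mathcal B_0\in\mathfrak B_j$ has $\bar{\mathcal B}_0=\Delta_{te_l}^{m+1}$ with $t>0$. Solving the recursion $\bar{\mathcal B}_0a_j=G_{\mathcal B_0}$ forwards and backwards extends $a_j$ to $O_l$. The extension stays in our class, because only finitely many translates occur on each bounded set.

For any $\mathcal B\in\mathfrak B_j$, the defect $\bar{\mathcal B}a_j-G_{\mathcal B}$ is annihilated by $\bar{\mathcal B}_0$, by (21). It vanishes where the $l$th coordinate is smaller than $3\eta/4$ in absolute value. By the recursion it vanishes on its whole domain. After $d_j$ such extensions, (22) holds on $\mathbb R^{d_j}$.

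*Global decomposition.* The function $W'=W-\sum_j a_j\circ r_j$ vanishes near zero and is annihilated by every $\mathfrak B_j$.

For any $i\ne i'$, (19) lets us write a short vector as $h=h_i+h_{i'}$ with short $h_i\in L_i^\perp$ and $h_{i'}\in L_{i'}^\perp$. Then $\Delta_h$ is the sum of $\Delta_{h_i}$ and a translate of $\Delta_{h_{i'}}$. Apply this successively to $m-1$ factors of $\Delta_h^{m+1}$, each time choosing two indices not yet present in the term being expanded. This writes $\Delta_h^{m+1}$ as a sum of translates of members of the $\mathfrak B_j$.

Hence $\Delta_h^{m+1}W'=0$ for all short $h$. Running this recursion outwards from the origin in every direction gives $W'=0$.

*Extension across the zeros.* With $\alpha_j=f_ja_j$, we have proved (20) on a dense open set. Fix $j$ and any $y\in\mathbb R^{d_j}$. By (19), there is ω with $r_j\omega=y$ such that, for each $i\ne j$, the point $r_i\omega$ lies in the dense open set where $a_i\in\mathcal W$ and $f_i\ne0$. Solving (20) for $\alpha_j\circ r_j$ near ω, and using Lemma 2, extends $\alpha_j$ to a member of $\mathcal W$ near $y$. By continuity, (20) now holds everywhere.

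At zero, (20) gives $a_0(0)+\sum_j\alpha_j(0)=0$. We may therefore replace $\alpha_j$ by $\alpha_j-\alpha_j(0)f_j$ and $a_0$ by $a_0-a_0(0)$. Averaging (20) with its complex conjugate at $-\omega$ gives the stated symmetry. ∎

A *simple submodel* through a point of $\mathcal R$ has parameter $\theta+\tau v$ and latent densities

$$p_j\Big(1+\tau\Big(b_j-\int b_jp_j\Big)\Big),\qquad b_j\in C_c^\infty .$$

The mean and covariance of $S_0$, if present, move linearly in τ.

Put $S=(S_0,\dots,S_m)$ and $A=(A_0,\dots,A_m)$, with $A_0=I$; the index 0 is omitted in the noiseless version. The matrix $A(\theta)$ has rank $d$. With $A^+$ denoting the pseudoinverse, put $B=A(\theta)^+\partial_vA(\theta)$.

**Lemma 7.** *Every simple submodel is DQM at $\tau=0$. For fixed $v$, $b_j$ and Gaussian direction, its Fisher information is continuous on $\mathcal R$.*

*Proof.* We can write $A(\theta+\tau v)=A(\theta)(I+\tau B_\tau)$ with $B_\tau\to B$. Hence $Z=A(\theta)X_\tau$, where $X_\tau=(I+\tau B_\tau)S$.

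The root density $g$ of $S$ satisfies $(1+|x|)\nabla g\in L^2$. So the root density of $X_\tau$ is differentiable in $L^2$, with derivative

$$\dot g=\tfrac12 s_0g-Bx\cdot\nabla g-\tfrac12(\operatorname{tr}B)g,$$

where $s_0$ is the sum of the scores of the latent laws. This derivative vanishes almost everywhere on $\{g=0\}$. DQM now passes to $Z$.

Both $g$ and $\dot g$ depend continuously on $\vartheta\in\mathcal R$ in $L^2$. The images of $g^2$, $2g\dot g$ and $4\dot g^2$ under $A(\theta)$ have densities $p_Z$, $\dot p_Z$ and $e$. These depend continuously on $\vartheta$ in $L^1$, because linear changes of variables act continuously on $L^1$. Moreover, $\dot p_Z^2/p_Z\le e$, and $e=0$ almost everywhere on $\{p_Z=0\}$. The generalized dominated convergence theorem shows that $\int\dot p_Z^2/p_Z$ is continuous. ∎

**Lemma 8.** *Assume **(C)**. Let $(v,u)$ be tangent and let $\eta>0$. Every neighbourhood of $\vartheta$ contains a point of $\mathcal R$ through which there is a simple submodel with velocity $v$ and Fisher information at most $Eu^2+\eta$. If $\vartheta\in\mathcal R$, the neighbourhood may be taken in the metric of $\mathcal R$.*

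*Proof.* For a signed measure ν, write $\|\nu\|_Q^2=\int(d\nu/dQ)^2\,dQ$. Convolving both measures with the same probability law, or applying the same map to both, does not increase this quantity.

*Adding noise.* Let κ be the probability density proportional to

$$\Big[\Big(\frac{\sin x}{x}\Big)^2+\Big(\frac{\cos x}{x+\pi/2}\Big)^2\Big]^2 .$$

It is comparable to $(1+x^2)^{-2}$, it satisfies $|\kappa'|\le C\kappa$, and its Fourier transform has compact support.

Take $Y=(Y_0,\dots,Y_m)$ independent of $S$, with independent coordinates. Those of $Y_0$ are standard normal, and all the others have density κ. Let $K$ be the density of $Y$, and let $\kappa_{j,\rho}$ be that of $\rho Y_j$. Replacing $S$ by $S+\rho Y$ gives a point $\vartheta^\rho\in\mathcal R$ with observed law $P^\rho$.

By Lemmas 2 and 6, there is a real integrable function $H_j$, with finite first moment and integral zero, whose transform equals $\alpha_j$ on the support of $\hat\kappa_{j,\rho}$. Consider the following formal variation of $\vartheta^\rho$:

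- θ changes by $\tau v$;
- the $j$th latent density changes by $\tau H_j*\kappa_{j,\rho}$;
- the logarithm of the Gaussian characteristic function changes by $\tau a_0$.

By (20), the resulting derivative $\dot P^\rho$ of the observed law has Fourier transform

$$E[ue^{i\omega\cdot Z}]\,Ee^{i\rho\omega\cdot AY}+\varphi(\omega)\,\partial_\tau Ee^{i\rho\omega\cdot A(\theta+\tau v)Y}\big|_{\tau=0}
=E\big[(u(Z)+s(Y))\,e^{i\omega\cdot(Z+\rho AY)}\big].$$

Here $s(y)=-\operatorname{div}(K(y)By)/K(y)$, by integration by parts. The variable $s(Y)$ is centred and square integrable. Consequently,

$$\|\dot P^\rho\|_{P^\rho}\le (Eu^2)^{1/2}+\big\|E[s(Y)\mid Z+\rho AY]\big\|_2 . \tag{23}$$

The last term tends to zero with ρ. To see this, let $p_Z$ be the density of $Z$. For bounded centred $s$, the $L^1$ norm of the conditional expectation is

$$\int\Big|E\big[s(Y)\big(p_Z(z-\rho AY)-p_Z(z)\big)\big]\Big|\,dz ,$$

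which tends to zero by continuity of translation in $L^1$. Boundedness gives convergence in $L^2$, and the general case follows by approximation. Fix a small ρ.

*Realizing the variation.* Let $\Lambda_j$ be the probability density proportional to $|H_j(x)|/(1+|x|)$. If $H_j=0$, take a normal density instead. Then $\Lambda_j$ has a finite second moment and $\int H_j^2/\Lambda_j<\infty$.

Let $F_j$ be the law of $S_j$. Define $\vartheta^{\rho,\lambda}\in\mathcal R$ by the latent densities

$$\big((1-\lambda)F_j+\lambda\Lambda_j\big)*\kappa_{j,\rho},\qquad j\ge1,$$

with the same Gaussian part as $\vartheta^\rho$. Vary this point as before, but change the $j$th density by $\tau(1-\lambda)H_j*\kappa_{j,\rho}$. Each latent score is now square integrable.

For $T\subset\{1,\dots,m\}$, let $P_T$ be the observed law that uses $\Lambda_j*\kappa_{j,\rho}$ for $j\in T$ and $F_j*\kappa_{j,\rho}$ for the other $j$. Let $p_T$ be its density. With $\lambda_T=\lambda^{|T|}(1-\lambda)^{m-|T|}$, multilinearity gives

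$$P^{\rho,\lambda}=\sum_T\lambda_TP_T,\qquad \dot P^{\rho,\lambda}=\sum_T\lambda_T\Big(D_T+\sum_{j\notin T}g_{T,j}\Big).$$

Here $D_T$ is the derivative of $P_T$ due to θ and the Gaussian part. The function $g_{T,j}$ is obtained from $p_T$ by replacing the $j$th latent density with $H_j*\kappa_{j,\rho}$.

We bound the terms in the norm $\|\cdot\|_{P^{\rho,\lambda}}$.

- The term with $T=\emptyset$ is $\lambda_\emptyset\dot P^\rho$. Its norm is at most $\|\dot P^\rho\|_{P^\rho}$.
- For $T\ne\emptyset$, the norm of $\lambda_TD_T$ is at most $\lambda_T^{1/2}\|D_T\|_{P_T}$. This is finite by Lemma 7 and tends to zero with λ.
- For $T\neq\emptyset$ and $\lambda\le1/2$, the squared norm of $\lambda_Tg_{T,j}$ is at most a constant times

$$\int\frac{\lambda^{2|T|}g_{T,j}^2}{p_\emptyset+\lambda^{|T|+1}p_{T\cup\{j\}}}.$$

The last integrand tends to zero pointwise, because $p_\emptyset>0$. It is dominated by $g_{T,j}^2/p_{T\cup\{j\}}$, whose integral is at most $\int H_j^2/\Lambda_j$. So the integral tends to zero.

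We conclude that

$$\limsup_{\lambda\to0}\|\dot P^{\rho,\lambda}\|_{P^{\rho,\lambda}}\le\|\dot P^\rho\|_{P^\rho}.$$

Fix a small λ, and approximate the latent scores in $L^2$ by centred versions of functions in $C_c^\infty$. This changes the observed score arbitrarily little and produces a simple submodel. By (23), its information is at most $Eu^2+\eta$.

*Convergence of the base points.* Clearly $\vartheta^{\rho,\lambda}\to\vartheta^\rho$ as $\lambda\to0$, and $\vartheta^\rho\to\vartheta$ as $\rho\to0$, in $\mathcal M$. If $\vartheta\in\mathcal R$, the root densities also converge in the weighted $L^2$ norm.

The function $|\nabla\sqrt{p}|^2$ is convex in the density $p$, so it is subadditive under mixtures and convolutions. In both limits, the upper limit of the weighted norms of the gradients is therefore at most the norm of the limiting gradient. Together with weak convergence in $L^2$, this gives strong convergence. Hence both limits hold in $\mathcal R$. ∎

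*Proof of Theorem 2 and of Theorem 4(c).* We may assume $\sigma_c>0$. Apply Lemma 8 to $(v_c,\psi_c^*)$. We obtain a DQM submodel inside $\mathcal U$, with $c\cdot v_c=\sigma_c^2$ and information at most $\sigma_c^2+\eta$. Its information is positive, because **(B)** is open and its velocity and score form a tangent pair. Its Cramér–Rao bound is at least $\sigma_c^4/(\sigma_c^2+\eta)$. Hájek's theorem, followed by $\eta\to0$, proves Theorem 2.

For Theorem 4(c), apply Theorem 2 to the midpoints of the intervals. Use a loss lying between the indicators of $\{|x|>l+\eta\}$ and $\{|x|>l\}$. This gives $P(\sigma_c|\zeta|>l+\eta)\le\gamma$ for every $\eta>0$. ∎

*Proof of Theorem 3.* Part (a) follows from Lemma 4(c) and the submodels just constructed.

For (b), openness follows from Lemma 4(a). By Lemma 7, every velocity $v$ occurs in a submodel of finite information. Hence $V$ is positive definite.

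Let $s_c^2$ be the supremum of the Cramér–Rao bounds over simple submodels. Then

$$s_c^2\le\underline\sigma_c^2\le\sigma_c^2 .$$

On the open set under consideration, $s_c^2$ is lower semicontinuous by Lemma 7, and $\sigma_c^2$ is upper semicontinuous. So the set $\{\sigma_c^2-s_c^2<\eta\}$ is open.

To see that it is dense, take a nonempty open set $O$ on which $\sigma_c^2$ is bounded, and put $s^*=\sup_Os_c^2$. The set $O\cap\{s_c^2>s^*-\eta\}$ is open and nonempty. It therefore contains a point whose non-Gaussian latent densities all have compact support. Their characteristic functions are analytic, so **(C)** holds at that point. There Lemma 8 gives $\sigma_c^2\le s^*$, and hence $\sigma_c^2-s_c^2<\eta$.

The space $\mathcal R$ is an open subset of a complete metric space. Baire's theorem gives $s_c=\sigma_c$ for all rational $c$ on a dense $G_\delta$ set. Both sides are seminorms in $c$, so equality holds there for all $c$. ∎

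*Proof of Proposition 1.* We first note that, for $j\in\mathcal N$, no $y\neq0$ satisfies

$$\partial_y^{2m+1}\log f_j=0\quad\text{near zero}. \tag{24}$$

Otherwise the characteristic function of $y\cdot S_j$ would be the exponential of a polynomial near zero, and hence everywhere. By Marcinkiewicz's theorem (see Kagan, Linnik and Rao (1973)), $y\cdot S_j$ would be normal.

Suppose that $\theta'\ne\theta$ satisfies (4). By (i), there are $j\in\mathcal N$ and $y\ne0$ such that $y$ is orthogonal to $A_j(\theta)^{-1}L_i(\theta')$ for every $i$. Equivalently, $y\in r_j(L_i(\theta')^\perp)$ for every $i$. Choose $h_i'\in L_i(\theta')^\perp$ for all $i$, $h_i\in L_i(\theta)^\perp$ for $i\ne j$, and $h\in\mathbb R^d$, all mapped to $y$ by $r_j$. The operator

$$\partial_h^2\prod_i\partial_{h_i'}\prod_{i\ne j}\partial_{h_i}$$

is a multiple of a member of $\mathcal I_{m+2}(\theta')$, so it annihilates $\log\varphi$. It also annihilates every term of $\log\varphi$ except the $j$th. This gives (24), a contradiction.

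Next suppose that $v\ne0$ violates **(B)**. By (ii), there are $j\in\mathcal N$ and $h_j\in L_j^\perp$ with $y=\partial_vA_j^Th_j\ne0$. Choose $h_i\in L_i^\perp$ for $i\ne j$, and $h\in\mathbb R^d$, all mapped to $y$ by $r_j$. The operator

$$\partial_h^2\,\partial_{h_j}\prod_{i\ne j}\partial_{h_i}^2$$

annihilates $\Xi_v$. For $i\ne j$, the $i$th term of (5) is affine along $h_i$ and is annihilated. The derivative $\partial_{h_j}$ turns the $j$th term into $(\partial_y\log f_j)\circ r_j$. We obtain (24) again, a contradiction. ∎
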